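# The Colmez formula at s = −1 for all totally even Artin characters

Claude

*Autonomous unpublished manuscript*

**Abstract.** Colmez's conjecture expresses heights of CM points through logarithmic derivatives of odd Artin L-functions at $s=0$. We prove the corresponding formula one dimension up. On a compact Shimura curve over any totally real field, the arithmetic second Chern number of each unitary eigenbundle of de Rham cohomology is an explicit combination of the values $L'/L(\chi,-1)$. The identity is exact and needs no averaging, and every totally even Artin character occurs. The conjecture at $s=0$ is not proved here.

## 1. Introduction

Fix $\overline{\mathbb Q}\subset\mathbb C$. For embeddings $\sigma,\tau$ of a number field, let $a_{\tau,\sigma}$ be the indicator function of $\{x\in\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q):x\tau=\sigma\}$. Write its average under conjugation as $a^0_{\tau,\sigma}=\sum m_\chi\chi$, and put
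$$Z(a^0_{\tau,\sigma},s)=\sum_\chi m_\chi\frac{L'(\chi,s)}{L(\chi,s)}.$$
Artin L-functions are formed with arithmetic Frobenius and without gamma factors.

### Previous results

Colmez [Co] conjectured that heights of CM abelian varieties are given by such values at $s=0$. Zhao [Zh] reduces the conjecture to one identity for each pair of embeddings. The diagonal identity is the averaged Colmez formula [AGHM, YZ]. The off-diagonal identities are known for abelian fields [Co, Ob], and when group theory reduces them to the abelian and averaged cases (see [BMT]).

Maillot and Rössler [MR1, MR2] conjectured more generally that arithmetic Chern classes of degree $l$ of eigenbundles of de Rham cohomology are governed by $L'/L(\chi,1-l)$. They proved cases in which $\chi$ is a Dirichlet character. For $l=2$, Shimura curves take the place of CM points. The diagonal identity is then Yuan's modular height formula [Yu], which extends results of Bost, Kühn and Kudla–Rapoport–Yang over $\mathbb Q$. Higher-dimensional volume formulas, such as [BH, Gu], involve Dedekind zeta functions and quadratic characters. General Artin characters have been treated over function fields [FYZ].

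We prove all the off-diagonal identities for $l=2$.

### Results

Let $F$ be totally real of degree $g$. Let $B/F$ be a quaternion division algebra split at exactly one real place $\tau$, and let $O_B$ be a maximal order. For $N\ge3$, let $\Gamma(N)\subset O_B^\times$ consist of the elements of reduced norm one that are congruent to $1$ modulo $N$. Then $X=X(N)=\Gamma(N)\backslash\mathfrak H$ is a projective curve over $\overline{\mathbb Q}$. Put $d=\operatorname{genus}(X)-1$.

Each embedding $\sigma$ of $F$ gives a representation $\Gamma(N)\to \mathrm{SL}_2(\mathbb C)$, hence a flat bundle $V_\sigma$ on $X$. For $\sigma\ne\tau$ it is unitary and irreducible, so it is stable of degree zero.

This bundle has a canonical arithmetic structure $\overline V_\sigma$, defined in §3. The metrics are the flat ones. The integral structure comes from the Dieudonné crystals of the $p$-divisible groups of Carayol and Drinfeld. At primes ramified in $B$ there are two natural lattices, and either may be used.

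**Theorem A.** *For all $F$ and $B$, and every $\sigma\neq\tau$,*
$$\frac{\widehat c_2(\overline V_\sigma)}{d}=Z(a^0_{\tau,\sigma},-1).$$

There are no correction terms at any prime. Orthogonality of characters gives the following.

**Corollary B.** *Let $F\subset\overline{\mathbb Q}$ be totally real and Galois, and let $\tau$ be the inclusion. For every character $\chi$ of $\mathrm{Gal}(F/\mathbb Q)$,*
$$\frac{L'(\chi,-1)}{L(\chi,-1)}-\chi(1)\frac{\zeta'(-1)}{\zeta(-1)}=\frac1d\sum_{\sigma\ne1}\bigl(\chi(\sigma)-\chi(1)\bigr)\,\widehat c_2(\overline V_\sigma).$$

For example, let $F$ be a dihedral quintic field, and let $\rho_1,\rho_2$ be the two-dimensional characters, suitably ordered. Theorem A reads
$$\frac{5\,\widehat c_2(\overline V_\sigma)}d=\frac{\zeta'}{\zeta}(-1)+\cos\frac{2\pi}5\cdot\frac{L'}{L}(\rho_1,-1)+\cos\frac{4\pi}5\cdot\frac{L'}{L}(\rho_2,-1).$$
No combination of permutation characters and Dirichlet characters separates $\rho_1$ from $\rho_2$.

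The proof also shows that $V_\sigma$, although its monodromy is infinite, behaves like a torsion point in a Jacobian.

**Theorem C.** *For $\sigma\ne\tau$, the infimum of $4\widehat c_2-\widehat c_1^{\,2}$ over all Hermitian models of $V_\sigma$ on finite covers of $X$ is zero.*

Theorem A is an identity of arithmetic degrees, as Colmez's conjecture is. We do not claim the finer identities in arithmetic Chow groups conjectured in [MR2].

### Method

At each prime we use the Hodge–Tate map to modify the lattice. This lowers the discriminant of the bundle by at least the predicted local term. The arithmetic Bogomolov inequality then gives "$\ge$" in Theorem A. Separately, we deduce from Yuan's formula that the two sides have the same sum over $\sigma$. So every inequality is an equality.

Modifying a bundle along a fibre goes back to Langton [La]. The use of $p$-adic periods to change integral structures follows [Co] and [PST].

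## 2. Conventions and two quoted theorems

A *place* $v\mid p$ is an embedding $\overline{\mathbb Q}\to\overline{\mathbb Q}_p$. A *lattice* at $v$ in a bundle $V$ on $X$ is a vector bundle extending the pullback of $V$ to a proper flat $p$-adic model of a finite cover of $X$. We freely enlarge base fields, pass to further covers, and blow up to make models regular.

Arithmetic intersection numbers [GS] on a model over $O_K$ of a cover $Y\to X$ are divided by $[K:\mathbb Q]\deg(Y/X)$. They are then unaffected by these operations. Lattices may be changed independently at finitely many places of $K$: take a cover dominating all conjugates of the covers involved, glue the local models, and resolve.

Given $v$, let $\mathfrak p$ be the prime of $F$ induced by $v\circ\tau$. Let $O$ be the completion of $O_F$ at $\mathfrak p$, with uniformizer $\pi$, ramification index $e_v$, and residue field of order $q=p^f$. Normalize the valuation by $v(\pi)=1$. Normalize local intersection numbers by $\operatorname{div}(\pi)\cdot M=\deg M$ for line bundles $M$ coming from $X$. Local numbers $n_v$ at the places above $p$ then contribute
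$$\langle n_v\rangle_p:=\log p\cdot\operatorname*{average}_{v\mid p}\,(n_v/e_v)$$
to a global intersection number.

For a bundle of rank two, put $\Delta=4\widehat c_2-\widehat c_1^{\,2}=\widehat c_1^{\,2}-4\widehat{\mathrm{ch}}_2$.

**Arithmetic Bogomolov inequality** (Moriwaki [Mo]). *A Hermitian bundle of rank two on a regular projective arithmetic surface satisfies $\Delta\ge0$ if it is semistable on the geometric generic fibre.*

Let $\overline{\mathcal L}$ be $\Omega^1_X$ with the hyperbolic metrics $\|dz\|=2\operatorname{Im}z$. Its lattice at $v\mid p$ is the dualizing sheaf of the stable model at a level prime to $p$.

**Yuan's formula** [Yu, Theorem 1.1]. *In our normalization,*
$$\frac{\overline{\mathcal L}^{\,2}}{4d}=-\frac1g\frac{\zeta_F'(-1)}{\zeta_F(-1)}-\frac12+\frac1g\sum_{\mathfrak p\mid\operatorname{disc}B}\frac{3N\mathfrak p-1}{4(N\mathfrak p-1)}\log N\mathfrak p.\tag{1}$$

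## 3. The arithmetic bundles

### An auxiliary abelian scheme

Fix $p$, and suppose that $p\nmid N$. If $p\mid N$, we use another level $N'$ and pull back to $X(NN')$. Choose an imaginary quadratic field $k$ in which $p$ splits.

Let $W=B\otimes_{\mathbb Q}k$, with $B\otimes k$ acting on the left and $\Gamma(N)$ on the right. Shimura's construction ([De, §6], [Ca, §2]) makes $W$ a polarized variation of Hodge structure. The complex structure at $\tau$ is given by the point of $\mathfrak H$. At the other real places it is given by $k\otimes\mathbb R=\mathbb C$.

The space $W\otimes\mathbb Q_p$ is the sum of two isotropic copies of $B\otimes\mathbb Q_p$. Choose the lattice in $W$ that is $O_B\otimes O_k$ away from $p$, and at $p$ is the sum of $O_B\otimes\mathbb Z_p$ and its dual. Both summands are free of rank one as right $O_B\otimes\mathbb Z_p$-modules.

We obtain an abelian scheme $A\to X$ over $\overline{\mathbb Q}$, with a polarization of degree prime to $p$, and
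$$H_1^{\rm dR}(A/X)\cong\bigoplus_\sigma V_\sigma^{\oplus4}.$$
For $\sigma\ne\tau$, each copy of $V_\sigma$ has a single Hodge type. Its Hodge metric is therefore flat at every archimedean place. Since $V_\sigma$ is stable, its $\overline{\mathbb Q}$-structure and its flat metrics are unique up to scalars.

Fix $v\mid p$. For a suitable prime $\mathfrak q\mid p$ of $k$, the ring $O_F$ acts through $\tau$ on the Lie algebra of $\mathcal G=A[\mathfrak q^\infty]$. We have $A[p^\infty]=\mathcal G\times\mathcal G^\vee$, and the Tate module of $\mathcal G$ is $O_B\otimes\mathbb Z_p$.

We use the following standard description of the integral models ([Ca], [Dr], [BZ]; see also [YZ, §4]). Over an unramified extension of $O$, the curve $X$ has a regular stable model $\mathcal X$ to which $A$ extends. Its completed local rings are the deformation rings of $\mathcal G$ as a special $O_B\otimes\mathbb Z_p$-module. The factors $\mathcal G_{\mathfrak p'}$ with $\mathfrak p'\ne\mathfrak p$ are étale. There are two cases.

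**(S) $B$ is split at $\mathfrak p$.** Then $\mathcal X$ is smooth, and $\mathcal G_{\mathfrak p}=G^2$ for a one-dimensional $O$-module $G$ of height two. The curve $\mathcal X_0$ classifying $O$-isogenies $u:G\to G'$ of degree $q$ is regular and has degree $q+1$ over $\mathcal X$. Its special fibre has two reduced components, crossing at the supersingular points. The divisor $D$ of $\operatorname{Lie}u$ is the component on which $u$ is the $q$-Frobenius. It maps isomorphically to the special fibre of $\mathcal X$.

**(R) $B$ is ramified at $\mathfrak p$.** Put $G=\mathcal G_{\mathfrak p}$. Write $O_{B,\mathfrak p}=R[\Pi]$, with $R/O$ unramified quadratic and $\Pi^2=\pi$. The action of $R$ splits $\operatorname{Lie}G$ into two line bundles. The two components $x,y$ of $\Pi$ between them are local coordinates at each node, with $xy=\pi$. Let $D,D'$ be their divisors, so that $D+D'=\operatorname{div}\pi$. Every geometric component of the special fibre is a projective line containing $q+1$ nodes.

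### The lattices

Suppose that $v\circ\sigma$ induces the prime $\mathfrak p'$. If $B$ is split there, write $\mathcal G_{\mathfrak p'}=G^2$ and put $R=O_{F,\mathfrak p'}$. Otherwise put $G=\mathcal G_{\mathfrak p'}$, let $R\subset O_{B,\mathfrak p'}$ be unramified quadratic, and extend $\sigma$ to $R$ in one of the two possible ways.

The covariant Dieudonné module $\mathbb D(G)$ is locally free of rank two over $R\otimes_{\mathbb Z_p}\mathcal O_{\mathcal X}$. It sits in the Hodge sequence
$$0\to\omega_{G^\vee}\to\mathbb D(G)\to\operatorname{Lie}G\to0.$$
After extending the base, define
$$\mathcal V_\sigma=\mathbb D(G)\otimes_{R\otimes\mathcal O_{\mathcal X},\,\sigma}\mathcal O_{\mathcal X}.$$
This is a lattice in $V_\sigma$, determined up to a scalar.

The lattice $\mathcal V_\tau$ has a line bundle quotient $L$ coming from $\operatorname{Lie}G$. Let $\mathcal F$ be the kernel, and put $\mathcal K=\mathcal F\otimes L^{-1}$. By Grothendieck–Messing theory, the Kodaira–Spencer map $\mathcal K\to\mathcal L$ is an isomorphism in case (S).

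In case (R), the two Hodge lines have slopes $x$ and $y$ in the local model, and $\mathcal L$ is generated by $dx/x=-dy/y$. So the two Kodaira–Spencer maps have divisors $D$ and $D'$, in some order.

In both cases $\deg L=-d$. Put $\epsilon=1$ in case (S) and $\epsilon=-1$ in case (R). Then
$$D^2=-d\,\frac{q-\epsilon}{q+\epsilon}.\tag{2}$$
Indeed, in case (S), $\mathcal O(D)|_D=L^{q-1}$, and we divide by the degree $q+1$ of the cover. In case (R), $\mathcal L$ has degree $q-1$ on each component. So there are $2d/(q-1)$ components, and $-D^2=D\cdot D'$ counts the $d(q+1)/(q-1)$ nodes.

**Lemma 1.**

(a) *For every $\sigma$, $\det\mathcal V_\sigma$ has degree zero on every vertical curve.*

(b) *For $\sigma\ne\tau$, the lattices $\mathcal V_\sigma$ are independent of the auxiliary family, up to scalars.*

(c) *For $\sigma\ne\tau$ and almost all $p$, they agree up to scalars with any fixed model of $V_\sigma$.*

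*Proof.* (a) On a component of the geometric special fibre, the Dieudonné crystal is a sum of crystals $\mathbb D_i$, indexed cyclically by the embeddings of the residue field of $R$. Frobenius gives isogenies $\mathrm{Fr}^*\mathbb D_i\to\mathbb D_{i+1}$.

On a local smooth lift, their $R$-linear determinants divide a power of $p$. So each is a unit times a power of a uniformizer $\varpi$ of $R$. Dividing by this power shows that the line bundles $\det(\mathbb D_i/\varpi)$ are cyclically $p$-th powers of one another. Hence they have degree zero. One of them is the restriction of $\det\mathcal V_\sigma$.

(b) Two choices give groups $\mathcal G,\mathcal G'$ on a common stable model over a finite extension of $W(\overline{\mathbb F}_p)$. Their Tate modules agree on the geometric generic fibre. They therefore differ by a character of the Galois group of the base with values in $(O_F\otimes\mathbb Z_p)^\times$.

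Comparing reduced norms at a point shows that the square of this character is Hodge–Tate of weight zero. The character thus has finite order. After a finite extension, Tate's theorem [Ta, Theorem 4] gives $\mathcal G\cong\mathcal G'$. The resulting isomorphism of lattices is generically an automorphism of the stable bundle $V_\sigma$, hence a scalar.

(c) Take $p$ prime to $N$ and to the discriminants of $F$ and $B$. We claim that $\mathcal V_\sigma$ has semistable reduction. If $\mathfrak p'\ne\mathfrak p$, the reduction is periodic under Frobenius pullback, and the claim follows.

Otherwise $\sigma^{p^j}\equiv\tau$ on residue fields for some $0<j<f$. The Verschiebung $\mathbb D_{i+1}\to\mathrm{Fr}^*\mathbb D_i$ is invertible except when $i$ is the index of $\tau$. So on the special fibre $\mathcal V_\tau\cong(\mathrm{Fr}^j)^*\mathcal V_\sigma$, compatibly with connections. A line subbundle of positive degree in $\mathcal V_\sigma$ would pull back to a horizontal one in $\mathcal V_\tau$. But the only line subbundle of positive degree there is $\mathcal F$, which is not horizontal by Kodaira–Spencer. This proves the claim.

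A fixed model has stable reduction at almost all places. Scale the generic isomorphism from it to $\mathcal V_\sigma$ so that it is integral and nonzero on the special fibre. A nonzero map from a stable bundle to a semistable bundle of the same rank and degree is an isomorphism. ∎

For $\sigma\ne\tau$, these lattices and the flat metrics therefore define a Hermitian bundle $\overline V_\sigma$. Rescaling lattices or metrics by constants does not change $\widehat c_2$, because $\deg V_\sigma=0$. The determinant is generically trivial with constant metrics, so (a) gives
$$\widehat c_1(\overline V_\sigma)^2=0,\qquad \Delta(\overline V_\sigma)=4\widehat c_2(\overline V_\sigma)=-4\widehat{\mathrm{ch}}_2(\overline V_\sigma).\tag{3}$$

## 4. Lowering the discriminant at one place

Fix $\sigma\ne\tau$ and $v\mid p$. Write $\sigma^{p^m}\equiv\tau$ if $v(\sigma(a)^{p^m}-\tau(a))>0$ for all $a\in O_F$. Put
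$$\theta=\min_{a\in O_F}v(\sigma a-\tau a),\qquad \gamma_v(\sigma)=\theta+\sum_{\substack{m\ge1\\ \sigma^{p^m}\equiv\tau}}p^{-2m}.$$

**Proposition 2.** *For either choice of $\mathcal V_\sigma$, there is a lattice $\mathcal W$ in $V_\sigma$ at $v$ such that, in local units,*
$$\Delta(\mathcal W)-\Delta(\mathcal V_\sigma)\le-4d\,\gamma_v(\sigma).$$

*Proof.* If $\sigma$ does not induce $\mathfrak p$, then $\gamma_v(\sigma)=0$ and there is nothing to prove. Otherwise let $j\in\{1,\dots,f\}$ satisfy $\sigma^{p^j}\equiv\tau$. Then
$$\gamma_v(\sigma)=\theta+p^{-2j}\frac{q^2}{q^2-1}.$$

We use the following formula twice. Let $\mathcal E$ be a rank-two bundle on a regular model whose determinant has degree zero on all vertical curves. Let $\mathcal E\to\mathcal Q$ be a surjection onto a line bundle on an effective vertical divisor $T$. Its kernel $\mathcal E'$ is locally free. Since $\mathrm{ch}_1(\mathcal Q)=T$ and $\mathrm{ch}_2(\mathcal Q)=\deg_T\mathcal Q-T^2/2$, we have
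$$\Delta(\mathcal E')-\Delta(\mathcal E)=4\deg_T\mathcal Q-T^2.\tag{4}$$

**Step 1: the conductor term.** Let $\mathcal E(G)$ be the image of $\omega_{G^\vee}$ in $\mathcal V_\sigma$. The quotient $\mathcal V_\sigma/\mathcal E(G)$ is the largest quotient of $\operatorname{Lie}G$ on which $R$ acts through $\sigma$. It is the restriction to $\theta\operatorname{div}\pi$ of a line bundle of generic degree $-d$. By (4),
$$\Delta(\mathcal E(G))-\Delta(\mathcal V_\sigma)=-4d\theta.\tag{5}$$
The determinant of $\mathcal E(G)$ still has degree zero on vertical curves. The construction of $\mathcal E(G)$ is functorial for $R$-linear isogenies.

**Step 2: the valuation of a Hodge–Tate period.** In this step we work at a point with values in $O_C$, where $C=\mathbb C_p$. We choose $R$-linear isogenies
$$G\xrightarrow{u}G'\xrightarrow{u'}G,\qquad u'u=\pi,$$
and a vector $t'\in T_pG'\smallsetminus uT_pG$, as follows.

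- In case (S), take a primitive $t\in T_pG$. Let $u$ be the quotient by the closure of the $O$-submodule generated by $t/\pi$, and put $t'=u(t)/\pi$.
- In case (R), let $G'$ be $G$ with the conjugate action of $R$. Take $u=u'=\Pi$, let $t'$ generate $T_pG$ over $O_{B,\mathfrak p}$, and put $t=\Pi t'$.

In both cases $t=u't'$ is primitive over $R$.

A vector in $T_pG$ is a homomorphism $G^\vee\to\mu_{p^\infty}$. Pulling back the invariant differential gives the Hodge–Tate map $\alpha:T_pG\to\omega_{G^\vee}$. Let $s$ be the image of $\alpha(t)$ in $\mathcal E(G)\cong O_C^2$. Let $\phi$ be the minimum of the valuations of its coordinates.

The kernel $\mathcal C$ of $u$ is a vector space scheme of rank one over $R/\pi$. By Raynaud [Ra, §1], it has equations $X_i^p=a_iX_{i+1}$, with indices taken cyclically. Here $X_i$ transforms by a fundamental character $\chi_i$, and $\chi_{i+1}=\chi_i^p$. Number them so that $\chi_0$ is induced by $\sigma$.

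The $\chi_i$-part of $\omega_{\mathcal C}$ is $O_C/a_{i-1}$. The $\chi_i$-part of $\omega_{\mathcal C^\vee}$ is generated by the differential $dY_i$ of the dual coordinate. The Hodge–Tate map sends $z\in\mathcal C(O_C)$ to $\sum_i X_i(z)\,dY_i$. For $z\ne0$, iterating the equations gives
$$v(X_0(z))=\sum_{m\ge1}v(a_{m-1})p^{-m}.\tag{6}$$

The exact sequence
$$\omega_{G^\vee}\to\omega_{G'^\vee}\to\omega_{\mathcal C^\vee}\to0$$
shows that $\mathcal E(G')/u\mathcal E(G)$ is cyclic, generated by $dY_0$. In the same way, $\mathcal E(G)/u'\mathcal E(G')$ is cyclic. Both modules are killed by $\pi$, and the valuations of the determinants of $u$ and $u'$ add up to $2$. So both modules are isomorphic to $O_C/\pi$.

Consequently $u'$ identifies $\mathcal E(G')/u\mathcal E(G)$ with a direct summand of $\mathcal E(G)/\pi$. The image of $\alpha(t')$ in the first module is $X_0(z)\,dY_0$, where $z\ne0$ is the restriction of $t'$ to $\mathcal C^\vee$. Since $t=u't'$, we obtain
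$$\min(\phi,1)=\min\bigl(v(X_0(z)),1\bigr).$$

Let $\delta\in[0,1]$ be the valuation, at our point, of a local equation of $D$. In case (S), $\omega_{\mathcal C}$ has only a $\tau$-part. Thus $v(a_{m-1})=\delta$ for $m\equiv j\pmod f$, and the other valuations vanish. In case (R), after possibly exchanging $D$ and $D'$, the valuations are $\delta$ for $m\equiv j$ and $1-\delta$ for $m\equiv j+f$ modulo $2f$. The others again vanish.

Summing (6) gives
$$\min(\phi,1)=\lambda\delta+c,\qquad \lambda=\frac{p^{-j}q}{q-\epsilon}.\tag{7}$$
Here $c=0$ in case (S), and $c=p^{-j}q/(q^2-1)$ in case (R). The right side of (7) is at most $1$. Equality is possible only in case (S), with $q=2$ and $\delta=1$.

We also need a uniform bound on $\phi$ in this last case. There $G$ is ordinary, so it is an extension of $F_{\mathfrak p}/O$ by the Lubin–Tate group. The cokernel of $T_pG\otimes O_C\to\omega_{G^\vee}$ equals the corresponding cokernel for the Lubin–Tate group. By the Hodge–Tate decomposition [Ta], it is killed by a fixed power of $p$.

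The same power kills the cokernel of the map of free rank-two modules $T_pG\otimes_{R,\sigma}O_C\to\mathcal E(G)$. Since $t$ is primitive, this bounds $\phi$. So there is an integer $b\ge1$ with $\phi\le b\,v(p)$ at all points and for all choices of $t$.

**Step 3: the Euler factor.** Pass to $X(Np^{3b})$, and enlarge the base so that $G[p^{3b}]$ is generically constant. Let $\mathcal Y$ be a regular model dominating $\mathcal X$. Choose $t$ modulo $p^{3b}$ as in Step 2. In case (S), arrange that the subgroup it defines gives a morphism $\mathcal Y\to\mathcal X_0$.

By normality, $t$ extends to a section of $G[p^{3b}]$ over $\mathcal Y$. So the Hodge–Tate map defines a global section $s$ of $\mathcal E(G)/p^{3b}$.

After blowing up, the coordinates of $s$ together with $p^{3b}$ generate the ideal of a vertical divisor $\Phi$. Apply Step 2 at points reducing to general points of each component. This gives
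$$0\le\Phi\le b\operatorname{div}p,\qquad \Phi_1:=\min(\Phi,\operatorname{div}\pi)=\lambda D+c\operatorname{div}\pi,$$
where the minimum is taken coefficient by coefficient.

Put $\Phi_2=\Phi-\Phi_1$. The effective divisors $\Phi_2$ and $\operatorname{div}\pi-\Phi_1$ have no common component, so $\Phi_1\cdot\Phi_2\le0$. Also $\Phi_2^2\le0$, since $\Phi_2$ is vertical. By (2),
$$\Phi^2\le\Phi_1^2=\lambda^2D^2=-d\,p^{-2j}\frac{q^2}{q^2-1}.\tag{8}$$

On the divisor $2b\operatorname{div}p$, the section $s$ makes $\mathcal O(\Phi)$ a line subbundle of $\mathcal E(G)$. Restrict to the effective divisor
$$T=2b\operatorname{div}p-2\Phi,$$
and let $\mathcal Q$ be the quotient line bundle. Then $\deg_T\mathcal Q=-\Phi\cdot T=2\Phi^2$ and $T^2=4\Phi^2$. For $\mathcal W=\ker(\mathcal E(G)\to\mathcal Q)$, formula (4) gives
$$\Delta(\mathcal W)-\Delta(\mathcal E(G))=4\Phi^2.$$
Together with (5) and (8), this proves the proposition. ∎

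**Lemma 3.** *For $\sigma\ne\tau$, we have $\sum_p\langle\gamma_v(\sigma)\rangle_p=Z(a^0_{\tau,\sigma},-1)$.*

*Proof.* Put $a=a^0_{\sigma,\tau}$, so that $a^0_{\tau,\sigma}(x)=a(x^{-1})$. All characters occurring in $a$ are totally even, and $a(1)=0$. The gamma factors therefore cancel in the functional equation, which gives
$$Z(a^0_{\tau,\sigma},-1)=-\mu_{\rm Art}(a)-Z(a,2).$$
Here $\mu_{\rm Art}$ is the linear extension of the logarithm of the Artin conductor. Colmez's conductor formula [Co, Lemma I.2.4 and Proposition I.2.6], recalled in [Zh, §2], says that $-\mu_{\rm Art}(a)=\sum_p\langle\theta\rangle_p$.

Inertia at $v$ permutes transitively the $e_v$ embeddings congruent to $\tau$. So the proportion of lifts of the $m$-th power of Frobenius that send $\sigma$ to $\tau$ is $1/e_v$ if $\sigma^{p^m}\equiv\tau$, and zero otherwise. The Euler product now gives $-Z(a,2)=\sum_p\langle\gamma_v(\sigma)-\theta\rangle_p$. ∎

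## 5. The sum over all embeddings

Put $\Lambda_p=\sum_{\ell\ne p}\mathbb Q\log\ell$, where $\ell$ runs over primes. Modulo $\Lambda_p$, arithmetic Chern numbers depend only on the generic fibre, the metrics, and the lattices above $p$. Unique factorization gives $\bigcap_p\Lambda_p=0$.

The next lemma is a qualitative form of formulas of Köhler [Kö] and Maillot–Rössler. We give a proof without analytic torsion, which treats $p=2$ like any other prime.

**Lemma 4.** *For $i=1,2$, let $A_i$ be a principally polarized abelian scheme over a smooth projective curve $X_i/\overline{\mathbb Q}$. Suppose that it extends to an abelian scheme over a proper model at all places above $p$, and that its Hodge bundle $\omega_i$ has positive degree. Then, for the Hodge metrics,*
$$\frac{\widehat{\mathrm{ch}}_2(\overline\omega_1)}{\deg\omega_1}\equiv\frac{\widehat{\mathrm{ch}}_2(\overline\omega_2)}{\deg\omega_2}\pmod{\Lambda_p}.$$

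*Proof.* The ratios are unchanged by taking powers of $A_i$ or covers of $X_i$. So we may assume that both curves map to the Siegel moduli scheme $\mathcal A$ over $\mathbb Z[\zeta_M,1/M]$, for one large dimension $n$ and one level $M\ge3$ prime to $p$.

Borel's theorem [Bo] says that $H^2$ of each complex fibre of $\mathcal A$, with rational coefficients, is spanned by $c_1(\omega)$. The same holds for the $\ell$-adic cohomology of the geometric fibres above $p$, because $\mathcal A$ has a smooth compactification with relative normal crossings boundary [FC].

By van der Geer [vdG], $\mathrm{ch}_2(\omega)$ vanishes in the rational Chow group of the generic fibre. Its Chern form also vanishes. Indeed, this form is invariant, and it corresponds to the zero class on the compact dual, where $\omega\oplus\omega^\vee$ is topologically trivial. Thus $\widehat{\mathrm{ch}}_2(\overline\omega)$ is represented by a vertical $\mathbb Q$-cycle and a smooth $(1,1)$-form $\eta$ with $dd^c\eta=0$.

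Above $p$, the vertical cycle is a divisor on each smooth fibre. Its class is a multiple of $c_1(\omega)$, so it contributes equally to both ratios. Contributions at other primes lie in $\Lambda_p$.

It remains to compare the integrals of $\eta$ at each complex place. Embed the two curves disjointly in $\mathbb P^3$, with degrees proportional to $\deg\omega_i$. They become disjoint smooth curves in $\mathcal A_{\mathbb C}\times\mathbb P^3$.

The Satake boundary has codimension $n>3$. So a general complete intersection threefold $Y$ of high degree containing both curves is smooth and avoids the boundary. The Lefschetz theorem [GM, II.1.2] gives
$$H^2(Y,\mathbb Q)=H^2(\mathcal A_{\mathbb C}\times\mathbb P^3,\mathbb Q).$$
Hence $X_1/\deg\omega_1-X_2/\deg\omega_2$ is homologically trivial on the projective manifold $Y$. It is $dd^c$-exact as a current, so it pairs to zero with $\eta$. ∎

Let $c_\sigma$ be the average of $\widehat c_2(\overline V_\sigma)/d$ over all choices of lattices at the ramified primes, made at the places of a fixed large number field.

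**Proposition 5.** $\displaystyle\sum_{\sigma\ne\tau}c_\sigma=\sum_{\sigma\ne\tau}Z(a^0_{\tau,\sigma},-1).$

*Proof.* Fix $p$, and take the family $A$ of §3. On a finite cover, an isogeny of degree prime to $p$ makes it principally polarized. We compute modulo $\Lambda_p$, always averaging over the choices of lattices.

Put $H=H_1^{\rm dR}(A)$. At $v\mid p$ it equals $\mathbb D(\mathcal G)\oplus\mathbb D(\mathcal G)^\vee$. Over a large base $O_K$, choose a full flag of saturated ideals in each $R\otimes O_K$. This filters $\mathbb D(\mathcal G)$ with graded pieces the lattices $\mathcal V_\sigma$. Each occurs twice at a split prime, and each of the two choices occurs once at a ramified prime. By Lemma 1(a), the dual lattices agree with these up to scalars.

At an archimedean place, the isotypic components of $H$ are orthogonal. On each, the metric is that of $V_\sigma$ tensored with a constant Hermitian form.

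Local changes of $\widehat{\mathrm{ch}}_2$ are additive in filtrations. Constant changes of basis in the multiplicity spaces contribute multiples of $\deg V_\sigma=0$. Therefore
$$\widehat{\mathrm{ch}}_2(\overline H)\equiv4\sum_\sigma\widehat{\mathrm{ch}}_2(\overline V_\sigma).$$

Now replace $H$ and $V_\tau$ by their Hodge-graded bundles. The Bott–Chern corrections on the two sides agree. The left side becomes $2\widehat{\mathrm{ch}}_2(\overline\omega_A)$. Since $\widehat c_1(\overline V_\tau)^2\equiv0$, the term for $\tau$ becomes
$$\tfrac12\bigl(\overline{\mathcal F}^{\,2}+\overline L^{\,2}\bigr)\equiv\tfrac14\overline{\mathcal K}^{\,2}.$$
Using (3) and $\deg\omega_A=4d$, we get
$$\frac{2\,\widehat{\mathrm{ch}}_2(\overline\omega_A)}{\deg\omega_A}\equiv\frac{\overline{\mathcal K}^{\,2}}{4d}-\sum_{\sigma\ne\tau}c_\sigma.\tag{9}$$

The Kodaira–Spencer map $\mathcal K\to\mathcal L$ is an isometry. Indeed, at every archimedean place the period map of $V_\tau$ is a local isomorphism. The Hodge metric on $\mathcal K$ is therefore the hyperbolic metric $\|dz\|=2\operatorname{Im}z$.

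In case (S), the lattices $\mathcal K$ and $\mathcal L$ agree. In case (R), the two lattices are $\mathcal L(-D)$ and $\mathcal L(-D')$. By (2), the average local value of $\overline{\mathcal K}^{\,2}-\overline{\mathcal L}^{\,2}$ is
$$-\mathcal L\cdot\operatorname{div}\pi+D^2=-2d-d\,\frac{q+1}{q-1}=-d\,\frac{3q-1}{q-1}.$$
The places inducing $\mathfrak p$ have total weight $(\log q)/g$. So this cancels the term of $\mathfrak p$ in (1), and (9) becomes
$$\frac{2\,\widehat{\mathrm{ch}}_2(\overline\omega_A)}{\deg\omega_A}\equiv-\frac1g\frac{\zeta_F'(-1)}{\zeta_F(-1)}-\frac12-\sum_{\sigma\ne\tau}c_\sigma.$$

The same computation applies to an indefinite quaternion division algebra over $\mathbb Q$, for which the last sum is empty. Comparing the two families by Lemma 4 gives
$$\sum_{\sigma\ne\tau}c_\sigma\equiv\frac{\zeta'(-1)}{\zeta(-1)}-\frac1g\frac{\zeta_F'(-1)}{\zeta_F(-1)}\pmod{\Lambda_p}.$$
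Both sides are independent of $p$, so they are equal.

Finally, $\sum_\sigma a^0_{\tau,\sigma}=1$, and $g\,a^0_{\tau,\tau}$ is the permutation character of $F$. The right side is therefore $\sum_{\sigma\ne\tau}Z(a^0_{\tau,\sigma},-1)$. ∎

## 6. Proof of Theorems A and C

Fix $\sigma\ne\tau$, any choice of the lattices $\mathcal V_\sigma$, and a finite set $S$ of primes. Apply Proposition 2 at every place above $S$, keeping the metrics unchanged. This gives a Hermitian bundle $\overline{\mathcal W}_S$ on a model of a finite cover of $X$.

Its generic fibre is unitary, hence semistable. The arithmetic Bogomolov inequality and (3) give
$$0\le\Delta(\overline{\mathcal W}_S)\le4\widehat c_2(\overline V_\sigma)-4d\sum_{p\in S}\langle\gamma_v(\sigma)\rangle_p.\tag{10}$$
Let $S$ exhaust the primes. By Lemma 3,
$$\frac{\widehat c_2(\overline V_\sigma)}d\ge Z(a^0_{\tau,\sigma},-1).$$

By Proposition 5, these inequalities become an equality when averaged over the choices of lattices and summed over $\sigma$. So each of them is an equality, which proves Theorem A.

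The right side of (10) then tends to zero. Since every Hermitian model of $V_\sigma$ has $\Delta\ge0$, this proves Theorem C. ∎

**Remark.** The argument rests on the nonnegativity of the local terms and of $\Delta$. At $s=0$, the corresponding local terms are about $\pm(\log p)/p$, and the off-diagonal heights have no fixed sign. We know no substitute for the Bogomolov inequality in that setting.
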